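\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[On growth constants and topological minors]{On growth constants of graph classes closed under topological minors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every proper class of graphs closed under topological minors has $(\gamma+o(1))^n (n!)^{\Delta/2}$ members on $n$ labelled vertices, for some integer $\Delta \geq 2$ and some constant $\gamma$. When $\Delta \geq 3$, we give a formula for $\gamma$. Its possible values are exactly the positive integer multiples of $\Delta^{\Delta/2}/\Delta!$, and almost every member of the class is nearly $\Delta$-regular once boundedly many vertices are deleted. When $\Delta = 2$, every sufficiently large real number occurs as $\gamma$.
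\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Much is known about the number of graphs in a proper minor-closed class. Norine, Seymour, Thomas and Wollan \cite{NSTW} proved that such a class has at most $c^n n!$ members on $n$ labelled vertices. Bernardi, Noy and Welsh \cite{BNW} classified the possible orders of growth. They also conjectured that the number of members always has the form $(\gamma+o(1))^n n!$, and studied which \textbf{growth constants} $\gamma$ occur. For the existence of $\gamma$ when all excluded minors are $2$-connected, see \cite{McD}.

The same questions can be asked of classes which are only closed under topological minors, but two basic tools are then lost. These classes are not well-quasi-ordered by the relation that defines them. They also need not satisfy a bound $c^n n!$, since no cubic graph contains a subdivision of $K_5$. Chudnovsky, Loebl and Seymour \cite{CLS} recovered an exponential bound under extra hypotheses: if $H$ has maximum degree $d$, then the $d$-connected graphs of bounded degree with no subdivision of $H$ form at most $c^n$ isomorphism classes. They also showed that this can fail for $(d-1)$-connected graphs. This leaves the problem of finding which rates of growth are possible for such classes, and whether growth constants exist. We solve this problem for labelled graphs, with no assumption on degrees or connectivity.

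Call $\cG$ a \textbf{topological class} if it is a class of finite simple graphs which is closed under topological minors and does not contain all graphs. Write $\cG_n$ for the set of its members with vertex set $\{1,\dots,n\}$, and $g_n = |\cG_n|$. Our results are stated in terms of two integers.

The first is $\Delta = \Delta(\cG)$, the largest $D \geq 3$ such that $\cG$ contains every graph of maximum degree at most $D$. If there is no such $D$, we set $\Delta = 2$. For the second, let $Z$ be a finite set and $\cF$ a nonempty family of subsets of $Z$. Let $\cU(D,\cF)$ consist of all graphs obtained as follows: start with a graph of maximum degree at most $D$, add $Z$ as an independent set of new vertices, and join each old vertex to the elements of some member of $\cF$. When $\Delta \geq 3$, define
\[
m = m(\cG) = \max\{|\cF| \ : \ \cU(\Delta,\cF) \subseteq \cG\},
\]
the maximum being over all $Z$ and $\cF$. Both integers are finite by Lemma~\ref{finite}.

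We prove four main theorems.

\begin{theorem}\label{main1}
If $\cG$ is a topological class with $\Delta \geq 3$, then
\[
\lim_{n \to \infty} \left( \frac{g_n}{(n!)^{\Delta/2}} \right)^{1/n} = \lambda, \qquad \text{where } \lambda = m\,\frac{\Delta^{\Delta/2}}{\Delta!}.
\]
Every pair of integers $\Delta \geq 3$, $m \geq 1$ arises from some topological class.
\end{theorem}

Fix $h$ with $K_h \notin \cG$. For a graph $G$, let $b(G)$ be the minimum, over sets $Z \subseteq V(G)$ with $|Z| < h$, of the number of vertices of $G - Z$ whose degree in $G-Z$ is not $\Delta$.

\begin{theorem}\label{main2}
If $\cG$ is a topological class with $\Delta \geq 3$, and $\varepsilon > 0$, then the proportion of $G \in \cG_n$ with $b(G) \geq \varepsilon n$ is at most $2^{-\varepsilon n/8 + o(n)}$.
\end{theorem}

\begin{theorem}\label{main3}
If $\cG$ is a topological class with $\Delta = 2$, then $\lim_{n \to \infty} (g_n/n!)^{1/n}$ exists and is finite.
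\end{theorem}

\begin{theorem}\label{main4}
There is $\gamma_0$ such that every real $\gamma \geq \gamma_0$ equals $\lim_{n \to \infty} (g_n/n!)^{1/n}$ for some topological class with $\Delta = 2$.
\end{theorem}

Proper minor-closed classes have $\Delta = 2$, and for them Theorem~\ref{main3} is the statement conjectured in \cite{BNW}. We claim no priority for that special case. The other three theorems describe behavior which does not occur for minor-closed classes. In particular, there are only countably many minor-closed classes \cite{RS20}, so their growth constants cannot fill an interval.

For specific classes, $\Delta$ and $m$ are often easy to find. Two instances are worked out in Section~\ref{examples}.

\begin{corollary}\label{maincor}
{\rm (i)} For $t \geq 5$ and $s \geq 1$, the number of graphs on $\{1,\dots,n\}$ without $s$ vertex-disjoint subdivisions of $K_t$ is
\[
\left( \frac{2^{s-1}(t-2)^{(t-2)/2}}{(t-2)!} + o(1) \right)^n (n!)^{(t-2)/2}.
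\]
{\rm (ii)} A proper class closed under strong or weak immersions is a topological class, and it has $m = 1$ whenever $\Delta \geq 3$.
\end{corollary}

The difference between $\Delta = 2$ and $\Delta \geq 3$ lies in whether gluing graphs along small sets of vertices can increase the growth constant. When $\Delta \geq 3$ it cannot, so it is enough to count the graphs with no such decomposition into two large parts. These are the unbreakable graphs of Definition~\ref{unbr}. When $\Delta = 2$ it can, and we prove Theorem~\ref{main4} by adjusting the generating function of the pieces being glued. Theorems~\ref{main1}, \ref{main2} and \ref{main3} rest on two auxiliary statements.

\begin{theorem}\label{aux1}
Let $\cG$ be a topological class with $\Delta \geq 3$. There is an integer $k \geq 1$ such that, for every integer $q \geq 2$ and every real $\tau \geq 1$,
\[
\sum_{\substack{G \in \cG_n \\ G \text{ is } (q,k)\text{-unbreakable}}} \tau^{b(G)} \leq (\lambda + o(1))^n (n!)^{\Delta/2}.
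\]
\end{theorem}

\begin{theorem}\label{aux2}
Let $\cG$ be any class closed under induced subgraphs whose members all exclude a fixed graph as a minor. Then $(g_n/n!)^{1/n}$ converges to a finite limit.
\end{theorem}

\section{General definitions}\label{defs}

All graphs are finite and simple, and all classes are closed under isomorphism. For $W \subseteq V(G)$, we write $G[W]$ for the induced subgraph, $N(W)$ for the set of vertices outside $W$ with a neighbor in $W$, and $N[W] = W \cup N(W)$. A graph is \textbf{subcubic} if its maximum degree is at most $3$.

\begin{definition}
A \textbf{subdivision} of $H$ is obtained by replacing its edges by internally disjoint paths. The original vertices are its \textbf{branch vertices}. We call $H$ a \textbf{topological minor} of $G$ if some subgraph of $G$ is isomorphic to a subdivision of $H$.
\end{definition}

\begin{definition}
A \textbf{minor} of $G$ is a graph obtained from a subgraph of $G$ by contracting edges. Thus a $K_L$ minor is given by $L$ disjoint connected sets of vertices, called \textbf{branch sets}, with an edge between any two of them.
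\end{definition}

We use the standard fact that a subcubic minor of $G$ is also a topological minor of $G$.

\begin{definition}
We say that $H$ is \textbf{weakly immersed} in $G$ if its vertices can be mapped to distinct vertices of $G$, and its edges to edge-disjoint paths joining the images of their ends. It is \textbf{strongly immersed} if, in addition, no image of a vertex is interior to one of these paths.
\end{definition}

\begin{definition}\label{unbr}
A \textbf{separation} of $G$ is a pair $(A,B)$ with $A \cup B = V(G)$ and no edge between $A \setminus B$ and $B \setminus A$. Its \textbf{order} is $|A \cap B|$. The graph $G$ is \textbf{$(q,k)$-unbreakable} if it has no separation of order at most $k$ with $|A \setminus B| \geq q$ and $|B \setminus A| \geq q$.
\end{definition}

\begin{definition}
Fix $q$. A \textbf{$d$-spider} with \textbf{center} $v$ in a graph $G$ consists of $d$ disjoint paths of $G - v$, called \textbf{legs}, each having $q$ vertices and starting at a neighbor of $v$.
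\end{definition}

\begin{definition}
The \textbf{core} of a graph is the induced subgraph which remains after repeatedly deleting vertices of degree at most $1$.
\end{definition}

We need two counts of graphs with given degrees. By pairing half-edges, the number of graphs on $\{1,\dots,n\}$ with degrees $d_1,\dots,d_n$ of sum $2f$ is at most
\begin{equation}\label{pairing}
\frac{1 \cdot 3 \cdots (2f-1)}{d_1! \cdots d_n!}.
\end{equation}
Bender and Canfield \cite{BC} showed that for $D$-regular graphs, with $D$ fixed and $n$ large and even, this is the correct number up to a constant factor. Adding an isolated vertex when $n$ is odd and using Stirling's formula, we see that the number of graphs on $\{1,\dots,n\}$ of maximum degree at most $D$ is at least
\begin{equation}\label{regular}
\left( \frac{D^{D/2}}{D!} + o(1) \right)^n (n!)^{D/2}.
\end{equation}

\section{Clique minors}\label{minors}

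We treat graphs differently according to whether they have a large clique minor. For those which do not, we use the following results, due respectively to Mader \cite{Mader67}, to Alon, Seymour and Thomas \cite{AST}, and to Amini, Fomin and Saurabh \cite{AFS}.

\begin{theorem}\label{sparse}
For each $h$ there is an integer $c$ such that the following hold for all $n \geq 1$.
\begin{enumerate}
\item[(i)] An $n$-vertex graph with no $K_h$ minor has at most $cn/2$ edges, and so has a vertex of degree at most $c$.
\item[(ii)] Such a graph has a set of at most $c\sqrt{n}$ vertices whose deletion leaves components with at most $2n/3$ vertices each.
\item[(iii)] There are at most $c^n$ such graphs up to isomorphism.
\end{enumerate}
\end{theorem}

A large clique minor, on the other hand, can be used to link vertices in any prescribed pattern.

\begin{theorem}[Robertson and Seymour {\cite[Section 5]{RS13}}]\label{link}
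Let $T \subseteq V(G)$, and suppose that $G$ has a clique minor with at least $3|T|/2$ branch sets. Suppose that there is no separation $(A,B)$ of order less than $|T|$ such that $T \subseteq A$ and some branch set is disjoint from $A$. Then for every partition of $T$ into nonempty sets $T_1,\dots,T_r$, there are disjoint connected subgraphs $G_1,\dots,G_r$ with $V(G_i) \cap T = T_i$.
\end{theorem}

\begin{remark}
Theorem~\ref{link} is also central to the structure theory of graphs with an excluded subdivision. Grohe and Marx \cite{GM} used it to bound the number of vertices of large degree, and the corresponding step in our proof of Theorem~\ref{aux1} follows their idea. Liu and Thomas \cite{LT} used spiders to obtain structure depending on the maximum degree of the excluded graph. Mader \cite{Mader01} proved that average degree at least $d + \varepsilon$ and large enough girth force a subdivision of any given graph of maximum degree $d+1$. We do not need these three theorems. Our reduction to large girth is the greedy spanner construction of \cite{ADDJS}.
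\end{remark}

\begin{remark}
Separators were used by Dvo\v{r}\'ak and Norine \cite{DN} to prove bounds of the form $c^n n!$. The proof of Theorem~\ref{aux2} is an encoding of the same kind, in which the pieces are counted as members of $\cG$. Using an infinite antichain to vary a growth rate is an idea of Albert and Linton \cite{AL} for permutation classes, with which Vatter \cite{Vatter} obtained a half-line of growth rates. Theorem~\ref{main4} is an analogue of Vatter's result. Its antichain is a variant of the well-known antichain of cycles with doubled edges.
\end{remark}

\section{Proofs}\label{proofs}

We start with the finiteness of our two parameters.

\begin{lemma}\label{finite}
If $\cG$ is a topological class, then $K_h \notin \cG$ for some $h$. If $\Delta \geq 3$, then $\Delta \leq h-2$ and $1 \leq m \leq 2^{h-1}$.
\end{lemma}

\begin{proof}
Every graph is a subgraph of a complete graph, so $h$ exists. Since $K_h$ has maximum degree $h-1$, we have $\Delta \leq h-2$. The family $\{\varnothing\}$ shows that $m \geq 1$.

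Suppose that $\cU(\Delta,\cF) \subseteq \cG$, and let $Z_0$ be the union of the members of $\cF$. The complete graph on $Z_0$, with every edge subdivided twice, is a subgraph of a member of $\cU(\Delta,\cF)$. Hence $|Z_0| < h$ and $|\cF| \leq 2^{h-1}$.
\end{proof}

The next lemma finds subdivisions in unbreakable graphs.

\begin{lemma}\label{route}
Let $G$ be $(q,k)$-unbreakable and have a $K_{q+2k}$ minor. Let $F$ be a graph with $V(F) \subseteq V(G)$ and $|V(F)| + 2|E(F)| \leq k$. Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] Every vertex of $F$ has degree at least $q+k$ in $G$.
\item[(b)] Every $v \in V(F)$ is the center of a $\deg_F(v)$-spider in $G$, and the legs of all these spiders are pairwise disjoint and avoid $V(F)$.
\end{enumerate}
Then $G$ contains a subdivision of $F$ in which each vertex of $F$ is represented by itself.
\end{lemma}

\begin{proof}
Form $G^*$ from $G - V(F)$ as follows. For each edge $e$ of $F$ and each end $v$ of $e$, add a new vertex $t_{v,e}$ adjacent to all neighbors of $v$ in $G - V(F)$. Let $T$ be the set of new vertices, so that $|V(F)| + |T| \leq k$. The branch sets which avoid $V(F)$ give a clique minor of $G^*$, and there are at least $q + 2k - |V(F)| \geq 2|T|$ of them.

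Suppose that $(A,B)$ is a separation of $G^*$ of order less than $|T|$, with $T \subseteq A$ and some branch set disjoint from $A$. Every branch set which avoids $A \cap B$ then lies in $B \setminus A$. So $B \setminus A$ contains at least $q$ vertices of $G$.

The same is true of $A \setminus B$. In case (a), some $t_{v,e}$ lies in $A \setminus B$. It has at least $q + k - |V(F)|$ neighbors, all in $A$, and fewer than $|T|$ of them are in $B$. In case (b), assign the legs at $v$ to the vertices $t_{v,e}$. Each $t_{v,e}$ together with its leg is connected, and these $|T|$ sets are disjoint. One of them avoids $A \cap B$, and therefore lies in $A \setminus B$.

Removing $T$ and adding $V(F)$ to both sides now gives a separation of $G$ which contradicts unbreakability. So Theorem~\ref{link} applies to $G^*$. It gives disjoint paths joining $t_{u,e}$ to $t_{v,e}$, one for each edge $e = uv$ of $F$, with interiors in $G - V(F)$. Replacing each $t_{v,e}$ by $v$ gives the subdivision.
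\end{proof}

For Theorem~\ref{aux2}, we need to cut a graph into small pieces whose pattern of attachment is cheap to describe.

\begin{lemma}\label{pieces}
For each $h$ there is a constant $C$ with the following property. If $G$ has no $K_h$ minor and has $n \geq r \geq 1$ vertices, then there is a partition $V(G) = X \cup P_1 \cup \dots \cup P_p$ such that:
\begin{enumerate}
\item[(i)] $N(P_i) \subseteq X$ and $|N[P_i]| \leq 3r$ for every $i$;
\item[(ii)] the graph $Q$, obtained from $G[X]$ by adding for each $i$ a vertex with neighborhood $N(P_i)$, is a minor of $G$;
\item[(iii)] $|V(Q)| + |E(Q)| \leq Cn/\sqrt{r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Implied constants depend only on $h$. Apply Theorem~\ref{sparse}(ii) repeatedly to components with more than $r$ vertices, until none remains. When a component with $a$ vertices is split, charge $c/\sqrt{a}$ to each of its vertices. The charges at one vertex grow at least geometrically and sum to $O(1/\sqrt{r})$. So the set $X_0$ of deleted vertices has size $O(n/\sqrt{r})$.

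We bound the number of distinct neighborhoods of components of $G - X_0$ by a standard argument. Choose one component for each neighborhood, and process these in turn, starting from $J = G[X_0]$. If the neighborhood contains two vertices which are not adjacent in $J$, add one such edge to $J$. A path through the component shows that $J$ remains a minor of $G$. So at most $c|X_0|/2$ components add an edge. Each remaining neighborhood is a clique in the final graph $J$. Repeatedly removing a vertex of degree at most $c$ shows that $J$ has at most $2^c|X_0| + 1$ cliques. There are thus $O(n/\sqrt{r})$ distinct neighborhoods.

Group components with equal neighborhoods into clusters of at most $2r$ vertices, so that for each neighborhood at most one cluster has fewer than $r$ vertices. There are $O(n/\sqrt{r})$ clusters. Contracting one component of each cluster and deleting its other components gives a minor of $G$ with $O(n/\sqrt{r})$ vertices. By Theorem~\ref{sparse}(i), the sum of $|N(P)|$ over all clusters $P$ is $O(n/\sqrt{r})$.

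It follows that $O(n/r^{3/2})$ clusters have more than $r$ neighbors, and these contain $O(n/\sqrt{r})$ vertices in total. Let $X$ be their union with $X_0$, and let $P_1,\dots,P_p$ be the other clusters. Then (i) holds, the same contraction gives (ii), and Theorem~\ref{sparse}(i) gives (iii).
\end{proof}

With these lemmas we can prove the two auxiliary theorems.

\begin{proof}[Proof of Theorem~\ref{aux1}]
Fix the following finite list of graphs outside $\cG$:
\begin{itemize}
\item the graph $K_h$;
\item one graph of maximum degree $\Delta+1$;
\item for each $t < h$ and each family $\cF$ of more than $m$ subsets of $\{1,\dots,t\}$, one member of $\cU(\Delta,\cF)$.
\end{itemize}
These exist by the definitions of $\Delta$ and $m$. Let $L$ bound the number of vertices and the number of edges of each listed graph, and put $k = 3L$. Given $q$, put $D = q+k$ and $M = LD^{2q}$.

By Theorem~\ref{sparse}(iii), graphs with no $K_{q+2k}$ minor contribute at most $e^{O(n)} n!$ to the sum. This is negligible because $\Delta/2 > 1$. So let $G \in \cG_n$ be $(q,k)$-unbreakable with a $K_{q+2k}$ minor. Let $Z$ be its set of vertices of degree at least $D$. Lemma~\ref{route}(a), applied to $F = K_h$, shows that $|Z| < h$. Put $G' = G - Z$, and call $N(v) \cap Z$ the \textbf{color} of $v \in V(G')$. From now on all spiders are taken in $G'$.

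A ball of radius $2q$ in $G'$ has at most $D^{2q}$ vertices. Given at most $L$ sets, not necessarily distinct, of at least $M$ vertices each, we can therefore greedily choose a vertex from each so that the chosen vertices are pairwise at distance more than $2q$. Spiders centered at such vertices are disjoint. This has two consequences.

\begin{enumerate}
\item[(A)] Fewer than $M$ vertices are centers of $(\Delta+1)$-spiders.
\item[(B)] Let $\cF$ be the family of colors which occur on at least $M$ centers of $\Delta$-spiders. Then $|\cF| \leq m$.
\end{enumerate}

If (A) failed, Lemma~\ref{route}(b) would give a subdivision of the listed graph of maximum degree $\Delta+1$. If (B) failed, identify $Z$ with $\{1,\dots,|Z|\}$ and take the listed member $U$ of $\cU(\Delta,\cF)$. Represent its vertices outside $Z$ by far apart centers of $\Delta$-spiders of the correct colors. Apply Lemma~\ref{route}(b) to the graph obtained from $U$ by deleting the edges which meet $Z$, keeping $Z$ as isolated vertices. The deleted edges are edges of $G$, so restoring them gives a subdivision of $U$. Both conclusions contradict $G \in \cG$.

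Now let $H$ be an edge-maximal spanning subgraph of $G'$ with no cycle of length at most $7q$. Balls of radius $3q$ in $H$ are trees. By maximality, every edge of $G'$ joins vertices at distance less than $7q$ in $H$. Thus, once $H$ is known, each vertex has a bounded number of possible neighborhoods in $G'$.

Let $H_0$ be the core of $H$. A vertex of degree $d$ in $H_0$ is the center of a $d$-spider, since each of its edges can be continued in $H_0$ without backtracking. Call a vertex \textbf{regular} if it belongs to $H_0$ and has degree $\Delta$ there, and let $I$ be the number of other vertices of $H$. The definition of the core gives
\[
|E(H)| \leq \frac12 \sum_{v \in V(H_0)} \deg_{H_0}(v) + |V(H) \setminus V(H_0)|.
\]
As $\Delta \geq 3$, a vertex outside $H_0$, or of degree less than $\Delta$ in $H_0$, contributes at most $(\Delta-1)/2$ to the right side. By (A), fewer than $M$ vertices have degree more than $\Delta$ in $H_0$. Hence
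\begin{equation}\label{edges}
|E(H)| \leq \frac{\Delta n - I}{2} + MD.
\end{equation}
There are $n^{O(1)}$ choices of $Z$ and $G[Z]$. We count the remaining choices in two cases.

\smallskip
\noindent\emph{Case 1: $I \geq n/\sqrt{\ln n}$.} The number of graphs with $f$ edges on a given set of at most $n$ vertices is at most $n^{2f}/f! \leq e^n n^f$. Given $H$, there are $e^{O(n)}$ choices of $G'$ and of the colors. Also $\tau^{b(G)} \leq \tau^n$. By (\ref{edges}), this case contributes at most
\[
n^{\Delta n/2} \exp\left( O(n) - \tfrac12 n \sqrt{\ln n} \right),
\]
which is negligible.

\smallskip
\noindent\emph{Case 2: $I < n/\sqrt{\ln n}$.} Call $v$ \textbf{good} if every vertex within distance $8q$ of $v$ in $H$ is regular. Degrees are bounded, so all but $o(n)$ vertices are good, uniformly in $G$. If $v$ is good, then every vertex at distance less than $8q$ from $v$ has degree exactly $\Delta$ in $H$.

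We claim that a good vertex $v$ incident with an edge $vw \in E(G') \setminus E(H)$ is the center of a $(\Delta+1)$-spider. The distance from $v$ to $w$ in $H$ is at least $2$ and less than $7q$. If it exceeds $2q$, take any $\Delta$-spider of $H$ at $v$ and any $q$-vertex path of $H_0$ starting at $w$. These are disjoint.

Otherwise, work in the ball of radius $3q$ about $v$ in $H$, viewed as a tree rooted at $v$. Take one leg descending from $w$, and one descending from each child of $v$. The child of $v$ which is an ancestor of $w$ has $\Delta - 1 \geq 2$ children, so its leg can be chosen to avoid $w$ and the descendants of $w$. This proves the claim.

By the claim and (A), only $o(n)$ vertices are incident with edges of $E(G') \setminus E(H)$. In particular $b(G) = o(n)$, and there are $e^{o(n)}$ choices of $G'$ given $H$. There are also $e^{o(n)}$ possible degree sequences for $H$. By (\ref{pairing}), (\ref{edges}) and Stirling's formula, the number of choices of $H$ is at most
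\[
e^{o(n)} \frac{(\Delta n/e)^{\Delta n/2}}{(\Delta!)^{n}} = e^{o(n)} \left( \frac{\Delta^{\Delta/2}}{\Delta!} \right)^n (n!)^{\Delta/2}.
\]
Finally, good vertices are centers of $\Delta$-spiders, so all but at most $2^h M$ of them have colors in $\cF$. There are boundedly many choices of $\cF$, so (B) leaves at most $m^n e^{o(n)}$ choices of colors. Multiplying these bounds proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{aux2}]
Choose $h$ so that no member has a $K_h$ minor, and write $a_n = g_n/n!$. Theorem~\ref{sparse}(iii) gives $a_n \leq c^n$. Deleting a vertex of degree at most $c$ shows that
\begin{equation}\label{onestep}
a_{n+1} \leq (n+1)^c a_n.
\end{equation}
We may therefore assume that every $a_n$ is positive. Fix a large integer $\ell$, and put $r = \lfloor \sqrt{\ell} \rfloor$ and $\delta = C/\sqrt{r}$, with $C$ as in Lemma~\ref{pieces}. We will bound $a_n$ in terms of $a_\ell$ for large $n$.

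For each isomorphism class of graphs, fix a representative with an ordered vertex set. Given $G \in \cG_n$, take the partition from Lemma~\ref{pieces} and identify $Q$ with its representative. This orders the sets $P_i$. Merge consecutive sets into batches, ending a batch $W$ as soon as $|N[W]| \geq \ell$. We get batches $W_1,\dots,W_s$ with
\[
\ell \leq |N[W_j]| \leq \ell + 3r \leq 2\ell,
\]
and a last, possibly empty, batch $W_{s+1}$ with $|N[W_{s+1}]| < \ell$. Write $w_j = |W_j|$ and $d_j = |N(W_j)|$. Both $|X|$ and $\sum_j d_j$ are at most $\delta n$, so
\begin{equation}\label{batches}
\frac{(1-\delta)n - \ell}{\ell + 3r} \leq s \leq \frac{(1+\delta)n}{\ell}.
\end{equation}

The \textbf{shape} of $G$ consists of the representative of $Q$, together with one of $2\ell + 2$ marks on each vertex. The mark records whether the vertex belongs to $X$, or represents a set which is not last in its batch, or represents the last set of a batch of a specified size. By Theorem~\ref{sparse}(iii), there are at most $(\delta n + 1)(c(2\ell+2))^{\delta n}$ shapes. The shape determines $s$ and all $w_j$ and $d_j$.

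Given the shape, there are $n!/\prod_j w_j!$ ways to choose the labels of the vertices in $X$ and the sets $W_j$. These choices determine $G[X]$ and every set $N[W_j]$. The graph $G$ is the union of $G[X]$ and the graphs $G[N[W_j]]$, and each of the latter is a member of $\cG$ on a known vertex set. So each shape contributes at most $\prod_j g_{w_j+d_j}/w_j!$ to $a_n$. For $j \leq s$, (\ref{onestep}) gives
\[
\frac{g_{w_j+d_j}}{w_j!} \leq (2\ell)^{d_j} a_{w_j+d_j} \leq (2\ell)^{d_j + 3cr} a_\ell,
\]
and the factor for $j = s+1$ is at most $2^{\ell^2}$. Therefore
\[
a_n \leq 2^{\ell^2} (\delta n+1) \big(2\ell c(2\ell+2)\big)^{\delta n} \max_s \big( (2\ell)^{3cr} a_\ell \big)^s,
\]
where $s$ ranges over (\ref{batches}).

Both $\delta \ln \ell$ and $(r \ln \ell)/\ell$ tend to $0$ as $\ell \to \infty$. Writing $\alpha_\ell = a_\ell^{1/\ell}$, we conclude that there are numbers $\eta_\ell \to 0$ with
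\[
\limsup_{n \to \infty} a_n^{1/n} \leq e^{\eta_\ell} \max\big( \alpha_\ell^{1-\eta_\ell}, \alpha_\ell^{1+\eta_\ell} \big).
\]
Let $\ell$ tend to infinity along a sequence on which $\alpha_\ell$ tends to its lower limit. This gives $\limsup a_n^{1/n} \leq \liminf a_n^{1/n}$.
\end{proof}

We turn to the main theorems. For the first two, it remains to show that breakable graphs do not increase the growth constant.

\begin{proof}[Proof of Theorems~\ref{main1} and \ref{main2}]
Take $Z$ and $\cF$ attaining $m$. On the $n - |Z|$ vertices outside $Z$, we may choose any graph of maximum degree at most $\Delta$, and then any member of $\cF$ for each vertex. So (\ref{regular}) gives
\begin{equation}\label{lower}
g_n \geq (\lambda + o(1))^n (n!)^{\Delta/2}.
\end{equation}

For the upper bound, take $k$ from Theorem~\ref{aux1} and put $q = 4k\Delta + 8$. For $\tau \geq 1$, define
\[
x_n(\tau) = (n!)^{-\Delta/2} \sum_{G \in \cG_n} \tau^{b(G)},
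\]
and let $y_n(\tau)$ be the contribution of the $(q,k)$-unbreakable graphs. Theorem~\ref{aux1} says that $\limsup y_n(\tau)^{1/n} \leq \lambda$.

Any other $G \in \cG_n$ has a separation $(A,B)$ of order $j \leq k$ such that $a = |A \setminus B|$ and $a' = |B \setminus A|$ satisfy $q \leq a \leq a'$. The graph is determined by $(A,B)$ and by the two members $G[A]$ and $G[B]$ of $\cG$. Vertices of $B \setminus A$ have the same neighbors in $G$ as in $G[B]$, so $b(G) \leq b(G[B]) + a + k$. There are at most $n!/(a!\,a'!)$ choices of $(A,B)$ with these sizes, and
\[
\frac{n!}{a!\,a'!} \left( \frac{(a+j)!\,(a'+j)!}{n!} \right)^{\Delta/2} \leq n^{k\Delta} \left( \frac{n!}{a!\,a'!} \right)^{1-\Delta/2} \leq n^{k\Delta} \binom{n}{a}^{-1/2},
\]
because $\Delta \geq 3$. Hence
\begin{equation}\label{recur}
x_n(\tau) \leq y_n(\tau) + n^{k\Delta} \sum_{j=0}^{k} \ \sum_{q \leq a \leq (n-j)/2} \binom{n}{a}^{-1/2} \tau^{a+k}\, x_{a+j}(1)\, x_{n-a}(\tau).
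\end{equation}
The indices $a+j$ and $n-a$ lie strictly between $k$ and $n$. By our choice of $q$,
\[
\varepsilon_n := (k+1)\, n^{k\Delta} \sum_{q \leq a \leq n/2} \binom{n}{a}^{-1/4} = O\big(n^{k\Delta + 1 - q/4}\big) = O(1/n).
\]

We first show that $\xi = \limsup x_n(1)^{1/n}$ is finite. Choose $n_0$ with $\varepsilon_n \leq 1/2$ for $n \geq n_0$. Then choose $R \geq 1$ so that $2y_n(1) \leq R^{n-k}$ for all $n > k$, and $x_n(1) \leq R^{n-k}$ for $k < n < n_0$. If the latter bound holds at all indices between $k$ and $n$, then
\[
x_{a+j}(1)\,x_{n-a}(1) \leq R^{n+j-2k} \leq R^{n-k}.
\]
So (\ref{recur}) gives $x_n(1) \leq R^{n-k}$ for all $n > k$, by induction.

Now set $\tau = 2^{1/8}$ and take any $\theta > \max(\lambda, \xi/\tau)$. Then $x_i(1) = O((\tau\theta)^i)$. Since $\binom{n}{a} \geq 2^a$ for $a \leq n/2$, there is a constant $C'$ such that every term of (\ref{recur}) satisfies
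\[
\tau^{a+k} x_{a+j}(1) \leq C'\, 2^{a/4} \theta^a \leq C' \binom{n}{a}^{1/4} \theta^a.
\]
Dividing (\ref{recur}) by $\theta^n$ yields
\[
\frac{x_n(\tau)}{\theta^n} \leq o(1) + C' \varepsilon_n \max_{i < n} \frac{x_i(\tau)}{\theta^i}.
\]
So $x_n(\tau)/\theta^n$ is bounded. As $\theta$ was arbitrary,
\[
\xi \leq \limsup_{n \to \infty} x_n(\tau)^{1/n} \leq \max(\lambda, \xi/\tau).
\]
Because $\xi$ is finite and $\tau > 1$, this forces $\xi \leq \lambda$, and then $\limsup x_n(\tau)^{1/n} \leq \lambda$.

The first of these bounds and (\ref{lower}) give the limit in Theorem~\ref{main1}. The second shows that $2^{b(G)/8}$ has average $e^{o(n)}$ over $\cG_n$, and Markov's inequality gives Theorem~\ref{main2}. Example~\ref{allpairs} shows that every pair $(\Delta,m)$ occurs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main3}]
Since $\Delta = 2$, some subcubic graph $H$ is not in $\cG$. No member of $\cG$ has $H$ as a topological minor, and hence none has $H$ as a minor. Theorem~\ref{aux2} applies.
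\end{proof}

\section{Examples}\label{examples}

Our first example supplies the last assertion of Theorem~\ref{main1}, and the next two prove Corollary~\ref{maincor}.

\begin{example}\label{allpairs}
Fix $D \geq 3$ and $r \geq 1$. Let $|Z| = r-1$, and let $\cF$ consist of the empty set and the singletons of $Z$. Let $\cG$ be the class of topological minors of members of $\cU(D,\cF)$. Each member of $\cG$ has at most $r-1$ vertices of degree more than $D+1$, so $\cG$ is a topological class.

Suppose that a member of $\cU(D,\cF)$ contains a subdivision of a $(D+1)$-regular graph. Each branch vertex outside $Z$ must use an edge to $Z$, and each vertex of $Z$ has degree at most $D+1$ in the subdivision. So there are at most $(r-1)(D+2)$ branch vertices. Thus $\Delta(\cG) = D$.

Clearly $m(\cG) \geq r$. Conversely, suppose that $\cU(D,\cF') \subseteq \cG$. Start from a large $D$-regular graph and use each member of $\cF'$ many times. The bound on the number of vertices of degree more than $D+1$ shows that every member of $\cF'$ has at most one element, and that their union has at most $r-1$ elements. So $m(\cG) = r$.
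\end{example}

\begin{example}
Let $t \geq 5$, and let $\cG$ consist of the graphs without $s$ disjoint subdivisions of $K_t$. Graphs of maximum degree at most $t-2$ contain no subdivision of $K_t$, while the union of $s$ disjoint copies of $K_t$ has maximum degree $t-1$. So $\Delta = t-2$.

In a member of $\cU(t-2,\cF)$, every subdivision of $K_t$ meets $Z$. We may therefore take $\cF$ to be the family of all subsets of a set of size $s-1$. On the other hand, suppose that the union of $\cF$ has at least $s$ elements. Joining $s$ of them to separate copies of $K_{t-1}$ gives a subgraph of a member of $\cU(t-2,\cF)$ with $s$ disjoint copies of $K_t$. So $m = 2^{s-1}$, which proves Corollary~\ref{maincor}(i). The same factor appears in the count by Kurauskas and McDiarmid \cite{KM} of graphs without $s$ disjoint cycles.
\end{example}

\begin{example}
A topological minor is strongly immersed, and a strongly immersed graph is weakly immersed. So it suffices to consider a proper class $\cG$ closed under strong immersions, and such a class is topological. Suppose that $\Delta \geq 3$ and $m \geq 2$. A family attaining $m$ has a nonempty member. Taking subgraphs, $\cG$ contains every graph $G$ with a vertex $z$ such that $G - z$ has maximum degree at most $\Delta$.

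Let $H$ have maximum degree $\Delta+1$. Subdivide each edge twice and add a vertex $z$. For each original vertex $v$ of degree $\Delta+1$, choose an incident edge $vv'$ and replace it by the path $vzv'$. The resulting graph lies in $\cG$. The edges of $H$ correspond to edge-disjoint trails whose interiors avoid $V(H)$, and shortening these to paths gives a strong immersion of $H$. So $H \in \cG$. As $H$ was arbitrary, this contradicts the definition of $\Delta$, and Corollary~\ref{maincor}(ii) follows.
\end{example}

The remaining examples will prove Theorem~\ref{main4}. Call a set $\cB$ of isomorphism classes of graphs \textbf{closed} if it consists of $K_2$ and some $2$-connected graphs, includes all cycles, and includes every $2$-connected topological minor of each of its members. Let $\cG(\cB)$ be the class of graphs all of whose blocks, other than isolated vertices, are in $\cB$. A subdivision of a $2$-connected graph lies within a single block, so $\cG(\cB)$ is closed under topological minors.

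For a graph $B$ with $v$ vertices and for $y > 0$, put
\[
w_B(y) = \frac{v\,y^{v-1}}{|\Aut B|}, \qquad f_{\cB}(y) = \sum_{B \in \cB} w_B(y).
\]
The cycles alone make $f_{\cB}(y)$ infinite for $y \geq 1$. The following standard lemma says that this one series determines the growth of $\cG(\cB)$.

\begin{lemma}\label{blocks}
For the class $\cG(\cB)$, we have $\limsup (g_n/n!)^{1/n} = \inf_{y > 0} e^{f_{\cB}(y)}/y$.
\end{lemma}

\begin{proof}
Let $T(x)$ be the exponential generating function of the rooted connected members. It has the same radius of convergence as $\sum g_n x^n/n!$, by the exponential formula. Uniqueness of the decomposition into blocks gives $T(x) = x \exp f_{\cB}(T(x))$; see \cite[Chapter 1]{HP}.

If $x > 0$ and $T(x)$ is finite, then $y = T(x)$ satisfies $x = ye^{-f_{\cB}(y)}$. Conversely, suppose that $0 < x \leq ye^{-f_{\cB}(y)}$. Set $T_0 = x$ and $T_{i+1} = x \exp f_{\cB}(T_i)$. Then $T_i$ counts the rooted members in which every vertex can be reached from the root through at most $i$ blocks, so $T_i$ increases to $T(x)$. By induction $T_i \leq y$, and thus $T(x)$ is finite. The radius of convergence is therefore $\sup_y ye^{-f_{\cB}(y)}$.
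\end{proof}

\begin{example}\label{necklace}
For $j \geq 2$, start with a cycle of length $2j$, whose vertices we call hubs. For each edge of the cycle, add a new path joining its ends. Give $j$ of these paths length $2$, and the other $j$ length $3$. We call the result a \textbf{necklace of level $j$}. It is planar and $2$-connected, has $5j$ vertices, and its hubs have degree $4$.

No necklace is a topological minor of a different one. To see this, let $S$ be a subdivision of a necklace inside a necklace $B$. Then $S$ is $2$-connected, its degrees are $2$ and $4$, and some hub $v$ of $B$ has degree $4$ in $S$. Both the edge and the added path from $v$ to the next hub $v'$ lie in $S$. If $v'$ had degree $2$ in $S$, then $v$ would be a cut vertex of $S$. So $v'$ has degree $4$. Continuing around the cycle gives $S = B$. The two necklaces then have the same level, hence the same number of vertices, and so they are isomorphic.

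Necklaces of level $j$ correspond to orbits of the dihedral group of order $4j$ on $\binom{2j}{j}$ patterns, and their automorphism groups are the stabilizers. So their total weight is
\begin{equation}\label{level}
W_j(y) = \sum_{B \text{ of level } j} w_B(y) = \frac54 \binom{2j}{j} y^{5j-1}.
\end{equation}

Let $\cB_0$ consist of $K_2$ and all $2$-connected proper topological minors of necklaces. This set is closed and contains no necklace. Adding necklaces to any closed set containing $\cB_0$ keeps it closed. The members of $\cB_0$ are planar, so Theorem~\ref{sparse}(iii) shows that $f_{\cB_0}(y) \to 0$ as $y \to 0$.
\end{example}

\begin{proof}[Proof of Theorem~\ref{main4}]
Fix a large real number $\gamma$. Call a closed set $\cB$ \textbf{admissible} if
\[
\{y \in [1/\gamma, 1] \ : \ f_{\cB}(y) \leq \ln(\gamma y)\}
\]
is nonempty. The displayed set is compact, since $f_{\cB}$ is a supremum of polynomials. Hence the union of an increasing sequence of admissible sets is admissible. By Lemma~\ref{blocks}, an admissible $\cB$ gives a class with $\limsup (g_n/n!)^{1/n} \leq \gamma$. We enlarge $\cB_0$ in two stages.

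For the first stage, list the $2$-connected subcubic graphs by number of vertices, and then by number of edges. The union of $\cB_0$ with any initial segment of this list is closed. There are at most $i^{3i}$ subcubic graphs on $i$ labelled vertices. So if $v \leq \gamma^{1/7}$ and $y = e/\gamma$, the listed graphs with at most $v$ vertices have total weight at most
\[
\sum_{i=2}^{v} i^{3i} y^{i-1} \leq \sum_{i \geq 2} (v^6 y)^{i-1} \leq \frac12
\]
for large $\gamma$. Also $f_{\cB_0}(y) \leq 1/2$ for large $\gamma$, and $\ln(\gamma y) = 1$. Adding all these graphs to $\cB_0$ therefore gives an admissible set. Adding the whole list does not, since the resulting class contains all subcubic graphs and (\ref{regular}) applies.

Add the listed graphs one at a time, and stop just before the first graph $B_*$ which would destroy admissibility. We say that $B_*$ is \textbf{rejected}. It has $v_* > \gamma^{1/7}$ vertices.

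For the second stage, put $j_0 = \lceil 5 \log_2 \gamma \rceil$, and go through the necklaces of level at least $j_0$ in order of level. Add each one if the result is admissible, and reject it otherwise. Let $\cB$ be the union of all the sets obtained. It is closed and admissible. By (\ref{regular}), $\cG(\cB)$ is a topological class with $\Delta = 2$. By Theorem~\ref{main3} it has a growth constant, which is at most $\gamma$.

Suppose that this constant is less than $\gamma$. Lemma~\ref{blocks} then gives $y$ with $f_{\cB}(y) < \ln(\gamma y)$, and necessarily $1/\gamma < y < 1$. The weight at $y$ of a single necklace tends to $0$ with its level. So only finitely many graphs were rejected. Let $B$ be the last one, which may be $B_*$.

For large $\gamma$ and $j \geq j_0$, we have $\binom{2j}{j} \geq 4^j/(2j+1) \geq 4j\gamma^5$. By (\ref{level}),
\[
W_j(y) \geq 5j\gamma^5 y^{5j-1}.
\]
If $B$ is a necklace, let $j$ be one more than its level. Then $w_B(y) \leq 5jy^{5j-6} \leq W_j(y)$, since $\gamma y > 1$. If $B = B_*$, let $j = \lfloor v_*/5 \rfloor$, which is at least $j_0$ for large $\gamma$. Then $w_B(y) \leq (5j+4)y^{5j-1} \leq W_j(y)$.

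In either case, all necklaces of level $j$ were added after $B$ was rejected. If $\cB'$ is the set which had been built when $B$ was considered, it follows that
\[
f_{\cB'}(y) + w_B(y) \leq f_{\cB'}(y) + W_j(y) \leq f_{\cB}(y) < \ln(\gamma y).
\]
So $\cB' \cup \{B\}$ was admissible, contrary to the rejection of $B$. The growth constant of $\cG(\cB)$ is therefore exactly $\gamma$.
\end{proof}

\begin{remark}
We have not tried to minimize $\gamma_0$, and we do not determine which smaller numbers are growth constants of topological classes.
\end{remark}

\end{document}
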